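\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{coro}[pro]{Corollary}
\newtheorem{remark}[pro]{Remark}
\newtheorem{definition}[pro]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\Lim}{Lim}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\fup}{\overline f}
\newcommand{\flo}{\underline f}

\title{Absence of first-order transitions in the planar electron gas and in Riesz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the free energy of the two-dimensional electron gas, classical or quantum, is a continuously differentiable function of the density at every temperature. Thus the classical gas has no latent heat, and the quantum ground state cannot pass from a liquid to a Wigner crystal through a first-order transition, as Spivak and Kivelson predicted. More generally, we exclude density-driven first-order transitions for all Riesz interactions $|x|^{-s}$ in dimension $d\ge2$ with $0<|s-d|\le1$. The proof cuts two competing states into randomly oriented slabs and strains them so as to create an electric double layer.
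\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The renormalized energy $W$ of Sandier and Serfaty \cite{ss} is an interaction energy for infinitely many point charges in a neutralizing background. Serfaty and Tice \cite{st} showed that it gives optimal control of the field of the charges, both for points that fill the plane and for points confined to a line in the plane. One dimension higher, the second situation becomes the \emph{planar electron gas}: charges confined to a plane and repelling each other through the potential $1/|x|$. Petrache and Serfaty \cite{ps} extended $W$ to this case and to other Riesz kernels
\[
g(z)=|z|^{-s},\qquad z\in\R^d .
\]

For periodic configurations the definition is elementary. Let $\T_\ell=(\R/\ell\Z)^d$ and set
\[
g_\ell(z)=\ell^{-d}\!\!\sum_{\xi\in\frac{2\pi}{\ell}\Z^d\setminus\{0\}}\!\!\hat g(\xi)e^{i\xi\cdot z}\quad(0<s<d),
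\qquad
g_\ell(z)=\sum_{m\in\Z^d}g(z+\ell m)\quad(s>d).
\]
In the first case $\hat g$ is a positive multiple of $|\xi|^{s-d}$, and the omission of $\xi=0$ accounts for the background. In the second case no background is needed. The energy of $N$ points of $\T_\ell$ is
\begin{equation}\label{defW}
W(x_1,\dots,x_N)=\sum_{i<j}g_\ell(x_i-x_j)+\frac N2\lim_{z\to0}\big(g_\ell(z)-g(z)\big).
\end{equation}

The energy $W$ is meant to measure the disorder of a configuration. According to recent computer-assisted preprints \cite{oai,ms1,ms2}, in the plane it is minimized by the triangular lattice, for $1/|x|$ as well as for the logarithmic kernel. At the other end of the temperature scale, a fluid phase of the planar log gas has been constructed in \cite{bl}. We use none of these results. Our question concerns the passage between the two regimes: can the typical value of $W$ jump?

To formulate it, we consider two models. A \emph{classical} state $\Gamma$ is a symmetric probability density on $\T_\ell^N$. Its entropy is $S(\Gamma)=-\int\Gamma\log(N!\,\Gamma)$, and we put $K(\Gamma)=0$. A \emph{quantum} state is a density matrix $\Gamma$ on the antisymmetric (or symmetric) $N$-th tensor power of $L^2(\T_\ell;\mathbb C^q)$. Its kinetic energy is $K(\Gamma)=\operatorname{tr}(-\sum_i\Delta_i)\Gamma$ and its entropy is $S(\Gamma)=-\operatorname{tr}\Gamma\log\Gamma$. In both cases $W(\Gamma)$ is the expectation of \eqref{defW}, and we only consider states for which $K$, $W$ and $S$ are finite. Fix a temperature $T$, with $T>0$ in the classical case and $T\ge0$ in the quantum case, and let
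\[
F(\Gamma)=K(\Gamma)+W(\Gamma)-TS(\Gamma),\qquad F(N,\ell)=\inf_\Gamma F(\Gamma).
\]
The free energy per unit volume at density $\rho$ is
\begin{equation}\label{deff}
f(\rho)=\lim_{N\to\infty}\ell^{-d}F(N,\ell),\qquad \ell^d=N/\rho .
\end{equation}
Set $\tau=T$ in the classical case and $\tau=0$ in the quantum case. The dilate of $\Gamma$ by a factor $\lambda$ has free energy
\begin{equation}\label{dil}
\lambda^{-2}K(\Gamma)+\lambda^{-s}W(\Gamma)-TS(\Gamma)-\tau dN\log\lambda .
\end{equation}
Accordingly, the pressure of the state $\Gamma$ is
\begin{equation}\label{defp}
p(\Gamma)=\ell^{-d}\Big(\frac2dK(\Gamma)+\frac sdW(\Gamma)+\tau N\Big).
\end{equation}

When $s>d$, a first-order transition in the density is a coexistence of two densities, that is, an affine piece in the graph of $f$. When $s<d$, the background imposes the same density on all phases. A first-order transition is then a corner of $f$, at which two states have equal free energies and different pressures. For the classical gas such a corner is, by scaling, the same thing as a latent heat. We refer to \cite{lewin} for a survey of these models.

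Concavity shows that the classical gas can have a latent heat at no more than countably many temperatures. The large deviation theory of Lebl\'e and Serfaty \cite{ls} does not decide whether such temperatures exist, and regularity of the free energy appears as a hypothesis in the study of fluctuations \cite{se}. For the quantum planar electron gas, Monte Carlo calculations locate Wigner crystallization at a crossing of the energy curves of the liquid and the crystal \cite{tc,dn}. For the classical gas, early simulations reported a latent heat \cite{kvl}. Spivak and Kivelson \cite{sk}, and Jamei, Kivelson and Spivak \cite{jks}, argued on the basis of macroscopic free energy functionals that no such transition can occur in the plane, for either $s=1$ or $s=3$. The closest rigorous result that we know concerns classical spins with a summable interaction (see also the earlier work \cite{ve}).

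\begin{pro}[Biskup--Chayes--Kivelson \cite{bck}]\label{bck}
The Ising model on $\Z^d$ with a nearest-neighbor ferromagnetic coupling and an antiferromagnetic coupling decaying like $|x|^{-s}$, $d<s\le d+1$, has no spontaneous magnetization at any temperature.
\end{pro}

For $s<d$ there is no density contrast to exploit, and the mechanism proposed in \cite{sk,jks} is different. Take $s=d-1$, and suppose that two optimal states have pressures $p^+>p^-$. Arrange them in alternating slabs of width $L$, at a cost of order one per unit area of interface. Now stretch the first state and compress the second, with a strain $\eps/|y|$ at distance $|y|\ge1$ from an interface. This releases a work of order $\eps(p^+-p^-)\log L$, while the resulting double layer of charge costs $\eps^2\log L$. For small $\eps$ and large $L$ the mixture beats both states.

Two points in this argument are not clear for the microscopic model, where no decay of correlations is known. The first is the cost of an interface. A cut destroys correlations at all distances, and an error of order one on each dyadic scale would already exceed the gain when $p^+-p^-$ is small. The second is the response to the strain, which has to be computed up to an error $o(\log L)$ per unit area, although the interaction is not integrable. We show that a cut with random orientation and exponentially distributed width has bounded cost, because the kernel that it removes is essentially of positive type. The same positivity forces every almost optimal state to carry little energy at large scales, and this controls the response to the strain.

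Averaging over rotations to obtain a kernel of positive type is an idea of Graf and Schenker \cite{gs}, who used it for lower bounds. We also use localization in Fock space \cite{hls,lewin2}, tilings by independent states as in \cite{ln,lls}, and changes of variables in the spirit of the transport method of \cite{se}.

\bigskip

We now state the results. Put $\kappa=1-|s-d|$ and, for $0<\eta\le\frac12$,
\[
\omega(\eta)=\eta^{\kappa/2}\quad\text{if }\kappa>0,\qquad
\omega(\eta)=|\log\eta|^{-1/2}\quad\text{if }\kappa=0 .
\]
Both theorems hold for the classical gas at every $T>0$, and for fermions and bosons at every $T\ge0$. The constants are uniform for densities in a compact subset of $(0,\infty)$.

\begin{theo}\label{main}
Let $d\ge2$ and $d-1\le s<d$. Then the limit \eqref{deff} exists and has the following properties.
\begin{enumerate}
\item The function $f$ is of class $C^1$ on $(0,\infty)$. If $0<h=|\rho-\rho'|\le\frac12$, then
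\[
|f'(\rho)-f'(\rho')|\le
\begin{cases}
C\,h^{\kappa/(2-\kappa)}&\text{if }s>d-1,\\
C\,|\log h|^{-1/2}&\text{if }s=d-1 .
\end{cases}
\]
\item Let $0<\eta\le\frac12$, and let $\Gamma_N$ be any states of density $\rho$ with $\limsup\ell^{-d}F(\Gamma_N)\le f(\rho)+\eta$. Then
\begin{equation}\label{stab}
\limsup_{N\to\infty}\big|p(\Gamma_N)-\big(\rho f'(\rho)-f(\rho)\big)\big|\le C\omega(\eta).
\end{equation}
\end{enumerate}
\end{theo}

The same tools give a quantitative analogue of Proposition \ref{bck} for particles in the continuum. It covers the planar dipolar gas $d=2$, $s=3$.

\begin{theo}\label{main2}
Let $d\ge2$ and $d<s\le d+1$. Then the limit \e{}qref{deff} exists and $f$ is strictly convex. More precisely, for $0<\eta\le\frac12$,
\[
\frac{f(\rho_+)+f(\rho_-)}2-f\Big(\frac{\rho_++\rho_-}2\Big)\le\eta
\quad\Longrightarrow\quad|\rho_+-\rho_-|\le C\omega(\eta).
\]
\end{theo}

For the electron gas, Theorem \ref{main} has the following consequences.

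\begin{coro}\label{cor}
Let $d=2$ and $s=1$.
\begin{enumerate}
\item Let $\mathbf P_{N,\beta}$ be the probability measure on $\T_{\sqrt N}^N$ proportional to $e^{-\beta W}$. There is a continuous function $w$ on $(0,\infty)$ such that, for every $\beta>0$ and $0<t\le1$,
\[
\limsup_{N\to\infty}\frac1N\log\mathbf P_{N,\beta}\big(|W/N-w(\beta)|\ge t\big)\le-e^{-C_\beta/t^2}.
\]
\item The kinetic and interaction energies per unit area of the quantum ground states converge as $N\to\infty$ at every density, and their limits are continuous in the density.
\item Suppose that two sequences of states of density $\rho$ have the same limiting free energy $f_0$ per unit area, and that their limiting pressures differ by at least $t\in(0,1]$. Then $f(\rho)\le f_0-e^{-C/t^2}$.
\end{enumerate}
\end{coro}

By the third item, wherever a liquid branch and a crystal branch cross transversally, some third state lies strictly below both. The guaranteed gain is very small, so there is no conflict with simulations of moderate size.

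We do not prove that a crystal exists, and we do not identify any intermediate phase. In the quantum case at positive temperature, we say nothing about differentiability in $T$. The planar log gas, which corresponds to $s=d-2$, lies outside our range: for $s<d-1$ the double layer yields only a bounded gain per unit area.

\bigskip

Section \ref{sec2} contains the estimates on pair correlations and the procedure for cutting and assembling states. In Section \ref{sec3} we compute the free energy of a strained slab and deduce the theorems and the corollary.

\begin{remark}
We always assume $d\ge2$ and $0<|s-d|\le1$, so that $s\ge1$. We write $\sigma=d-s$, $z=(z_1,z')$ and $\hat u(\xi)=\int u(z)e^{-i\xi\cdot z}dz$. The constants $c,C>0$ depend only on $d,s,q,T$ and a compact interval of densities. Sums over $r$ run over $r=1,2,4,8,\dots$
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{States and their pair correlations}\label{sec2}
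%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Elementary bounds}

For a suitable $c_s>0$ we have $g=g^\flat+g^\sharp$, where
\[
g^\flat(z)=c_s\int_0^1t^{s-1}e^{-t|z|}\,dt,\qquad g^\sharp(z)=c_s\int_1^\infty t^{s-1}e^{-t|z|}\,dt .
\]
The function $g^\flat$ is comparable to $(1+|z|)^{-s}$. The function $g^\sharp$ is comparable to $g$ on bounded sets and decays exponentially. The Fourier transform of $e^{-t|z|}$ is
\[
P_t(\xi)=c_d\,t\,(t^2+|\xi|^2)^{-(d+1)/2}>0 .
\]
If $s<d$, Poisson summation applied to $g^\sharp$ gives the Ewald formula
\begin{equation}\label{ewald}
2W={\sum_{i,j,m}}'g^\sharp(x_i-x_j+\ell m)-\frac{N^2}{\ell^d}\int g^\sharp
+\frac1{\ell^d}\sum_{\xi\ne0}\widehat{g^\flat}(\xi)\Big|\sum_je^{i\xi\cdot x_j}\Big|^2-Ng^\flat(0),
\end{equation}
where the prime excludes the terms with $i=j$ and $m=0$. For all $s$ we have $g_\ell(z)=\ell^{-s}g_1(z/\ell)$, so $g_\ell-g\to0$ uniformly on bounded sets as $\ell\to\infty$.

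We shall also use states with a random number of particles. These are mixtures $\bigoplus_n\pi_n\Gamma^{(n)}$ of $n$-particle states, with entropy $\sum_n\pi_n(S(\Gamma^{(n)})-\log\pi_n)$. Until the limit \eqref{deff} is known to exist, we denote the upper and lower limits by $\fup(\rho)$ and $\flo(\rho)$.

\begin{lem}\label{elem}
Let $\ell\ge1$.
\begin{enumerate}
\item A state on $\T_\ell$ with mean particle number $n$ satisfies $S\le\eps K+tn+C_\eps e^{-t}\ell^d$ for all $\eps>0$ and $t\ge1$. In particular, $K+n=o(\ell^d)$ implies $S\le o(\ell^d)$.
\item If $N\le A\ell^d$, then $F(N,\ell)\ge-C_A\ell^d$. If $N/\ell^d$ lies in the given interval of densities, then $F(N,\ell)\le C\ell^d$, and $F(\Gamma)\le A\ell^d$ implies $K+|W|+|S|\le C_A\ell^d$.
\item The function $\fup$ is locally Lipschitz. If $N_j\to\infty$, $N_{j+1}/N_j\to1$ and $N_j/\ell_j^d\to\rho$, then $\fup(\rho)\le\limsup_j\ell_j^{-d}F(N_j,\ell_j)$.
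\end{enumerate}
\end{lem}

\begin{proof}
The first item is the Gibbs variational principle for the ideal gas with one-body energy $-\eps\Delta+t$, or $t$ in the classical case.

We have $W\ge-C_A\ell^d$, by \eqref{ewald} if $s<d$ and trivially if $s>d$. The first item gives $F\ge\frac12K+W-C_A\ell^d$. This proves the lower bound on $F$, the bounds on $K$ and $W$, and the upper bound on $S$. For the lower bound on $S$, use $S\ge0$ in the quantum case and $TS=W-F$ in the classical case. To bound $F(N,\ell)$ from above when $s<d$, use independent uniform particles, the constant wave function, or a Slater determinant of plane waves, whose exchange energy is nonpositive. When $s>d$, place the particles in well separated balls centered on a cubic grid.

By \eqref{dil} and the second item, $\ell^{-d}F(N,\ell)$ is a locally Lipschitz function of $N/\ell^d$, uniformly in $N$. Given a large $N$, let $N'=N_j$ be the first term of the sequence that is at least $N$, so that $N'-N=o(N)$. Take an almost optimal state of $N'$ particles on $\T_{\ell_j}$ and pass to its $N$-particle marginal. The kinetic energy and the two terms of \eqref{defW} are multiplied by factors $1+o(1)$. By subadditivity, the entropy decreases by at most the entropy of the $(N'-N)$-particle marginal, which is at most $o(N)$ by the first item. Hence $F(N,\ell_j)\le F(N_j,\ell_j)+o(N)$, and the third item follows.
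\end{proof}

Averaging a state over the translations of $\T_\ell$ leaves $K$ and $W$ unchanged and does not decrease $S$. It is therefore enough to study translation invariant states.

\begin{definition}
A \emph{phase} of density $\rho$ is a sequence of translation invariant states $\Gamma_N$ on $\T_\ell$, $\ell^d=N/\rho$, with $\limsup\ell^{-d}F(\Gamma_N)\le\fup(\rho)+1$, together with a free ultrafilter on the integers $N$. We write $\Lim$ for limits along the ultrafilter. The limits of $K,W,S,F$ per unit volume are denoted by $K_\infty,W_\infty,S_\infty,F_\infty$, and $p_\infty=\Lim p(\Gamma_N)$.
\end{definition}

No ergodicity is assumed. The ultrafilter only spares us the extraction of subsequences.

\subsection{The pair correlation functional}

Fix a phase. Let $G_N$ be the average over all rotations of the measure
\[
\ell^{-d}\,\mathbb E\,{\sum_{i,j,m}}'\delta_{x_i-x_j+\ell m}
\]
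on $\R^d$, and put $\la u\ra_N=\int u\,dG_N-\rho^2\int u$. By Poisson summation,
\begin{equation}\label{spec}
\la u\ra_N=\int\hat u\,d\Sigma_N-\rho\,u(0),
\end{equation}
where $\Sigma_N$ is the rotation average of the positive measure $\ell^{-2d}\sum_{\xi\ne0}\mathbb E|\sum_je^{i\xi\cdot x_j}|^2\delta_\xi$. In particular,
\[
V_N(t):=\rho+\la e^{-t|\cdot|}\ra_N=\int P_t\,d\Sigma_N\ge0 .
\]
If $s>d$, then $2\ell^{-d}W(\Gamma_N)=\int g\,dG_N$. If $s<d$, then \eqref{ewald} reads
\begin{equation}\label{WV}
2\ell^{-d}W(\Gamma_N)=\la g^\sharp\ra_N+c_s\int_0^1t^{s-1}\big(V_N(t)-\rho\big)\,dt .
\end{equation}
In both cases $\int g^\sharp dG_N\le C$ for large $N$. Hence the number of particles in a unit ball has bounded second moment, and by the Cauchy--Schwarz inequality $G_N$ gives mass at most $C$ to every unit ball.

We may thus define $\la u\ra=\Lim\la u\ra_N$ for integrable $u$ with $|u|\le Cg$ near the origin and $|u|\le C|z|^{-d-\eps}$ at infinity. We also set $V=\Lim V_N$. The functions $V_N$ are uniformly Lipschitz on compact subsets of $(0,\infty)$, so $\Lim$ commutes with integration over such sets. By positivity,
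\begin{equation}\label{Vbound}
\int_0^1t^{s-1}V(t)\,dt\le\Lim\int_0^1t^{s-1}V_N(t)\,dt\le C .
\end{equation}

When $s<d$ we need to extend $\la\cdot\ra$ to kernels that decay only like $g$ and have little regularity in $z_1$. For $\alpha\in\{0,1,2\}^d$ let $|\alpha|_*=\min(\alpha_1,1)+\alpha_2+\dots+\alpha_d$. For $u$ continuous away from the origin, set
\[
[u]_1=\sup_{|z|\le2}\frac{|u|}g,\qquad
[u]_r=\max_{\alpha\in\{0,1,2\}^d}r^{|\alpha|_*-\sigma}\int_{A_r}|\partial^\alpha u|\quad(r\ge2).
\]
Here $A_r=\{r/2\le|z|\le2r\}$, and the derivatives may be measures. The Leibniz rule gives a convenient criterion. If $r\ge2$ and $|\partial^\alpha v|\le Cr^{-s-j-|\alpha|_*}$ on $A_r$ for all $\alpha\in\{0,1,2\}^d$, then for any function $B$ of one variable
\begin{equation}\label{leib}
[B(z_1)v]_r\le Cr^{-j}\int_{-2r}^{2r}\big(r^{-1}|B|+|B'|+|B''|\big).
\end{equation}
Choose a smooth radial partition of unity $\sum_r\psi_r=1$, with $\psi_1$ supported in $\{|z|\le2\}$ and $\psi_r=\psi(\cdot/r)$ supported in $A_r$ for $r\ge2$. Finally let
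\begin{equation}\label{er}
e_r=r^{-s}\Big(1+\int_{1/r}^1V(t)\frac{dt}t\Big).
\end{equation}
By \eqref{Vbound}, $\sum_re_r\le C$.

\begin{lem}\label{kernel}
Let $s<d$.
\begin{enumerate}
\item We have $|\la\psi_ru\ra|\le C[u]_r\,e_r$. Hence $\la u\ra:=\sum_r\la\psi_ru\ra$ is well defined when $\sup_r[u]_r<\infty$, and it depends only on the spherical means of $u$.
\item If $u(z)=\int_0^2m(t)e^{-t|z|}dt$ with $|m(t)|\le Ct^{s-1}$, then $\la u\ra=\int_0^2m(t)(V(t)-\rho)\,dt$.
\end{enumerate}
\end{lem}

\begin{proof}
The case $r=1$ follows from $\int g^\sharp dG_N\le C$. For $r\ge2$, the definition of $[u]_r$ gives $|\widehat{\psi_ru}|\le C[u]_r\,r^\sigma\Psi$, where
\[
\Psi(\xi)=(1+r|\xi_1|)^{-1}(1+|\xi_1|)^{-1}\prod_{i\ge2}(1+r|\xi_i|)^{-2}.
\]
This decay justifies \eqref{spec} for $\psi_ru$. We claim that the mean of $\Psi$ over the sphere $|\xi|=a$ is at most
\begin{equation}\label{sph}
C(1+ra)^{-d}(1+a)^{-1}.
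\end{equation}
This is clear if $ra\le1$. Otherwise, cover the sphere by the sets $\{|\xi_i|\ge a/\sqrt d\}$. On each of them the normalized surface measure is at most $Ca^{1-d}$ times Lebesgue measure in the remaining coordinates. The set with $i=1$ contributes at most $C(ra)^{-1}(1+a)^{-1}(ra)^{1-d}$. A set with $i\ge2$ contributes at most
\[
C(ra)^{-2}a^{1-d}r^{2-d}\int_0^a\frac{dt}{(1+t)^2}=C(ra)^{-d}(1+a)^{-1}.
\]
This proves the claim.

The quantity \eqref{sph} is in turn bounded by $Cr^{-d}\int_{1/r}^1P_t(\xi)\,dt/t$. To see this, keep only the values of $t$ comparable to $1/r$, to $a$, or to $1$, according as $a\le1/r$, $1/r\le a\le1$, or $a\ge1$. Since $\Sigma_N$ is positive and rotation invariant, the first item follows from \eqref{spec}.

For the second item, let $u_\eps=\int_0^\eps m(t)e^{-t|\cdot|}dt$. The formula holds for $u-u_\eps$, which decays exponentially. Moreover $[u_\eps]_r\le C\min(1,(\eps r)^s)$, so $\la u_\eps\ra\to0$ as $\eps\to0$ by dominated convergence. We conclude with \eqref{Vbound}.
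\end{proof}

The second item also holds for $s>d$, by absolute convergence. For $s<d$, together with \eqref{WV} and \eqref{Vbound}, it shows that
\begin{equation}\label{Wstar}
W_*:=\tfrac12\la g\ra\le W_\infty .
\end{equation}
In that case we set
\[
F_*=K_\infty+W_*-TS_\infty,\qquad p_*=\tfrac2dK_\infty+\tfrac sdW_*+\tau\rho .
\]

The long-range correlation energy that is removed, per unit area, when a phase is cut into independent slabs of width $L$ is
\[
J(L)=\tfrac12\big\la g^\flat(z)\min(|z_1|,L)\big\ra .
\]
We have $|J(L)|\le C(1+L)$. This is immediate for $s>d$, and for $s<d$ it follows from the bound $[g^\flat\min(|z_1|,L)]_r\le C(1+L)$, a consequence of \eqref{leib}. On average there is a much better lower bound, which is the basis of both theorems.

\begin{pro}\label{cut}
For every phase and $0<\lambda\le1$,
\[
\int_0^\infty J(L)\,\lambda e^{-\lambda L}\,dL\ge\frac c\lambda\int_0^{\lambda/2}t^{s-1}V(t)\,dt-C .
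\]
\end{pro}

\begin{proof}
The bounds just mentioned allow us to integrate under $\la\cdot\ra$. The left side thus equals $\frac1{2\lambda}\la g^\flat(1-e^{-\lambda|z_1|})\ra$. By rotation invariance, this is the average of
\[
\frac1{2\lambda}\big\la g^\flat\,(1-e^{-\mu|z|})\big\ra,\qquad\mu=\lambda|\zeta_1|,
\]
over unit vectors $\zeta$. Now
\[
g^\flat(z)(1-e^{-\mu|z|})=c_s\int_0^{1+\mu}m(t)e^{-t|z|}\,dt,\qquad
m(t)=t^{s-1}\mathbf 1_{t\le1}-(t-\mu)^{s-1}\mathbf 1_{t>\mu}.
\]
Because $s\ge1$, the function $m$ is nonnegative on $(0,1]$. It equals $t^{s-1}$ on $(0,\mu]$, it satisfies $|m|\le1$ on $(1,1+\mu]$, and its integral over $(0,1+\mu]$ vanishes. Since $V\ge0$, and $V\le C$ on $[1,2]$, we get
\[
\big\la g^\flat\,(1-e^{-\mu|z|})\big\ra=c_s\int_0^{1+\mu}mV\ge c_s\int_0^\mu t^{s-1}V(t)\,dt-C\mu .
\]
It remains to note that $\mu\ge\lambda/2$ on a fixed proportion of the sphere.
\end{proof}

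\subsection{Localization and tiling}

Let $\theta$ be a Lipschitz function with $0\le\theta\le1$. The localization $\Gamma_\theta$ of a classical state is obtained by keeping each particle independently, with probability $\theta(x)^2$ for a particle at $x$. In the quantum case, one applies the second quantization of the isometry $u\mapsto(\theta u,\sqrt{1-\theta^2}\,u)$ and traces out the second Fock space; see \cite{hls,lewin2}. In both cases $\Gamma_\theta$ is a mixture of states with at most $N$ particles. Its one- and two-point densities are those of $\Gamma$ multiplied by $\theta(x)^2$ and $\theta(x)^2\theta(y)^2$. In the quantum case, the one-body density matrix $\gamma$ becomes $\theta\gamma\theta$.

If $\sum_j\theta_j^2=1$, then
\begin{equation}\label{subadd}
S(\Gamma)\le\sum_jS(\Gamma_{\theta_j}).
\end{equation}
Indeed, the $\Gamma_{\theta_j}$ are the marginals of a state whose entropy is at least $S(\Gamma)$. In the classical case this state is the randomly labeled configuration. In the quantum case it is the image of $\Gamma$ under the second quantization of $u\mapsto(\theta_ju)_j$.

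Fix a smooth even probability density supported in $[-1,1]$, and let $\chi_L$ be its convolution with $\mathbf 1_{[0,L]}$. A nonnegative function with bounded second derivatives has a Lipschitz square root, so $\sqrt{\chi_L}$ is uniformly Lipschitz.

\begin{definition}\label{block}
Let $L,M\ge100$. A \emph{strain} is a smooth function $\delta$ supported in $[-1,L+1]$ such that
\[
|\delta|\le\tfrac12,\qquad\|\delta\|_{H^1(\R)}+\|\delta'\|_\infty\le C_0 .
\]
Here $C_0$ is a fixed constant, large enough for the choices made in Section \ref{sec3}. We write $\Delta=\int\delta$ and $\varphi(t)=\int_{-1}^t(1+\delta)$.

Given a phase, a large $N$ and a rotation $O$, the associated \emph{block} is the following state on $\R^d$. Rotate $\Gamma_N$ by $O$, localize it with the function $\theta$ defined by
\[
\theta(x)^2=\chi_L(x_1)\chi_M(x_2)\cdots\chi_M(x_d),
\]
and transport the result by $x\mapsto(\varphi(x_1),x')$. In the quantum case, transport means the unitary change of variables.
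\end{definition}

A block lives in a box with sides $L+2+\Delta,M+2,\dots,M+2$. Its density does not depend on $N$ or $O$. For a quantity $X$ attached to a block, we define its value per unit area by
\[
\mathcal A(X)=\limsup_{M\to\infty}M^{1-d}\,\Lim_N\int X\,dO .
\]

\begin{lem}\label{local}
For every phase and every strain,
\[
\mathcal A(K-TS)\le L(K_\infty-TS_\infty)-\big(\tfrac2dK_\infty+\tau\rho\big)\Delta+C .
\]
\end{lem}

\begin{proof}
The translates of $\theta^2$ by $L\Z\times(M\Z)^{d-1}$ add up to $1$. Keep the translates $\theta_j$ that are supported inside a fundamental cube of the rotated torus. There are $(1+o(1))\ell^d/(LM^{d-1})$ of them. The function $\theta_0=(1-\sum_j\theta_j^2)^{1/2}$ is uniformly Lipschitz and is supported on a set of volume $o(\ell^d)$. By translation invariance, the corresponding localized state has kinetic energy and mean particle number $o(\ell^d)$, hence entropy at most $o(\ell^d)$. All the other localized states have the same entropy. By \eqref{subadd}, this entropy is at least $LM^{d-1}(\ell^{-d}S(\Gamma_N)-o(1))$, uniformly in $O$.

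Transport does not change the quantum entropy. It adds to the classical entropy the amount
\[
\rho M^{d-1}\int\chi_L\log(1+\delta)=\rho M^{d-1}(\Delta+O(1)).
\]

In the quantum case, the one-body density matrix of $\Gamma_N$, traced over the spin, is diagonal in the plane waves. After localization and transport, the wave $e^{i\xi\cdot x}$ has kinetic energy
\[
\int\theta^2|D\xi|^2+(1+\delta)\big|D\nabla\big(\theta(1+\delta)^{-1/2}\big)\big|^2\,dx,\qquad
D=\operatorname{diag}\big((1+\delta)^{-1},1,\dots,1\big).
\]
The second term contributes at most $CM^{d-1}+CLM^{d-2}$. The rotation average of $|D\xi|^2$ is $|\xi|^2(1-2\delta/d+O(\delta^2))$. Summing over the occupied waves, we obtain $\mathcal A(K)\le K_\infty(L-2\Delta/d)+C$.
\end{proof}

We now assemble blocks into a trial state. For a state $\gamma$ on $\R^d$, let $I(\gamma)=\mathbb E\sum_{i<j}g(x_i-x_j)$.

\begin{lem}\label{tiling}
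Let $Q$ be a box with commensurable sides. Let $\gamma_1,\dots,\gamma_m$ be states with bounded particle numbers, bounded densities $n_j$, and finite $K$, $S$ and $I$, living in disjoint open boxes contained in $Q$. Let $n$ be the $Q$-periodic extension of $\sum_jn_j$, with Fourier coefficients $n_\xi$ and mean $\rho>0$. If $s>d$, assume that the boxes and their periodic copies are at mutual distance at least $1$. Then
\[
|Q|\,\fup(\rho)\le\sum_j(K-TS+I)(\gamma_j)+\mathcal M,
\]
where
\begin{align*}
\mathcal M&=\frac{|Q|}2\sum_{\xi\ne0}\hat g(\xi)|n_\xi|^2-\frac12\sum_j\iint g(x-y)n_j(x)n_j(y)&&\text{if }s<d,\\
\mathcal M&=\frac12\int_Q\int_{\R^d}g(x-y)n(x)n(y)\,\mathbf 1_{\{x,y\text{ in different boxes}\}}&&\text{if }s>d .
\end{align*}
\end{lem}

\begin{proof}
Let $\ell$ run through the common multiples of the sides of $Q$, and fill $\T_\ell$ with independent copies of the $\gamma_j$. Since the supports are disjoint, this product is a legitimate state for either statistics. Kinetic energies and entropies add, and the two-point density factorizes between different boxes. As $g_\ell-g\to0$ on bounded sets, the free energy of the product per cell tends to the right side of the claimed inequality, which we call $E$.

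Decompose the product according to its number of particles. This number is $O(\ell^d)$, so its law has entropy $O(\log\ell)$. By Chebyshev's inequality, it lies within $\ell^{2d/3}$ of $\rho\ell^d$ with probability tending to one. By Lemma \ref{elem}, the other values contribute at least $-o(\ell^d)$ to the free energy. Therefore some $N=\rho\ell^d+o(\ell^d)$ satisfies $F(N,\ell)\le\ell^dE/|Q|+o(\ell^d)$. The third item of Lemma \ref{elem} completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Free energy estimates for strained slabs}\label{sec3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we stack slabs taken from one or two phases and compare the result with $\fup$. For a strain $\delta$, put
\[
D_r(\delta)=1+\sup_t\int_t^{t+r}|\delta| .
\]
For a $\Lambda$-periodic function $v$ on $\R$, put
\[
\|v\|_\Lambda^2=\frac1\Lambda\sum_{\xi\in\frac{2\pi}\Lambda\Z\setminus\{0\}}|\xi|^{-\sigma}\Big|\int_0^\Lambda v(y)e^{-i\xi y}dy\Big|^2 .
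\]
The same notation applied to a compactly supported function refers to its periodization.

\begin{pro}\label{slab}
Let $s<d$, $L\ge100$ and $m\in\{1,2\}$. Consider $m$ phases of density $\rho$, indexed by a superscript $j$, and strains $\delta_j$ with $\sum_j\Delta_j=-2m$. The image of the measure $\chi_L\,dt$ under $\varphi_j$ lives on an interval of length $L+2+\Delta_j$. Place these images side by side, and let $\nu$ be the resulting $mL$-periodic density. Then
\begin{equation}\label{slabineq}
mL\fup(\rho)\le\sum_j\Big(LF_*^j-J^j(L)-p_*^j\Delta_j+C\sum_rD_r(\delta_j)\,e_r^j\Big)+C\|\nu-1\|_{mL}^2 .
\end{equation}
\end{pro}

\begin{proof}
{\it Step 1:} The mean charge

Let $M+3$ be a large multiple of $mL$. We apply Lemma \ref{tiling} to the $m$ blocks, placed side by side in a box $Q$ with sides $mL,M+3,\dots,M+3$. The density is $n(x)=\rho\,\nu(x_1)\prod_{i\ge2}\tilde\chi(x_i)$, where $\tilde\chi$ is the $(M+3)$-periodic extension of $\chi_M$. Its mean tends to $\rho$ as $M\to\infty$.

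The function $1-\tilde\chi$ has bounded integral and bounded variation over a period. Its Fourier coefficient at $\xi_i$ is therefore $O(M^{-1}(1+|\xi_i|)^{-1})$. By Parseval's identity in the other variables, the frequencies with $\xi'\ne0$ contribute to $\sum\hat g(\xi)|n_\xi|^2$ at most
\[
CM^{-2}\sum_{\xi_2\in\frac{2\pi}{M+3}\Z\setminus\{0\}}|\xi_2|^{-\sigma}(1+|\xi_2|)^{-2}\le C\frac{\log M}M .
\]
The frequencies with $\xi'=0$ produce the last term of \eqref{slabineq}.

We average over the rotation of each block, take the limits in $N$, and let $M\to\infty$. In view of Lemma \ref{local} and the continuity of $\fup$, it remains to prove that a single block $\gamma$, of density $n_\gamma$, satisfies
\begin{equation}\label{goal}
\mathcal A\Big(I(\gamma)-\frac12\iint g(x-y)n_\gamma(x)n_\gamma(y)\Big)\le LW_*-J(L)-\frac sdW_*\Delta+C\sum_rD_re_r .
\end{equation}

{\it Step 2:} Removing the transverse cutoff

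Write $h=z_1$ and $\chi=\chi_L$, and set
\[
X(t,h)=\chi(t)\chi(t+h),\qquad b(t,h)=\int_t^{t+h}\delta,\qquad
k(z)=\int X(t,h)\,g\big(h+b(t,h),z'\big)\,dt .
\]
Let $y_M(a)=M^{-1}\int\chi_M(t)\chi_M(t+a)\,dt$ and $Y_M(z)=\prod_{i\ge2}y_M(z_i)$. By the formula for the two-point density of a localized state, the left side of \eqref{goal} equals $\limsup_M\frac12\la kY_M\ra$.

The kernel $k$ vanishes for $|z_1|\ge L+2$. For $|z|\ge1$ it satisfies $|\partial^\alpha k|\le C_{L,\delta}|z|^{-s-\alpha_2-\dots-\alpha_d}$. For $M\ge L$, the product $kY_M$ vanishes on $A_r$ unless $r\le CM$, and for such $r$ we have
\[
\int_{-2r}^{2r}|y_M^{(j)}|\le Cr^{1-j},\qquad j=0,1,2 .
\]
Hence $[kY_M]_r\le C_{L,\delta}$ uniformly in $r$ and $M$. For fixed $r$ we have $[kY_M-k]_r\to0$. Lemma \ref{kernel} and dominated convergence show that the left side of \eqref{goal} is $\frac12\la k\ra$.

{\it Step 3:} Expanding the kernel

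Since $\int b(t,h)\,dt=h\Delta$, Taylor's formula gives
\begin{equation}\label{expand}
k=\big(L-\min(|h|,L)\big)g+\Delta\,h\,\partial_1g+R_1+R_2+R_3,
\end{equation}
where
\begin{align*}
R_1&=B_1(h)\,g,&B_1(h)&=\int X\,dt-(L-|h|)_+,\\
R_2&=-B_2(h)\,\partial_1g,&B_2(h)&=\int(1-X)\,b\,dt,\\
R_3&=\int\!\!\int_0^1(1-a)\,Xb^2\,\partial_1^2g(h+ab,z')\,da\,dt .
\end{align*}
The spherical mean of $h\,\partial_1g$ is $-\frac sdg$. Moreover $|\la g^\sharp\min(|h|,L)\ra|\le C$ uniformly in $L$, because $g^\sharp$ decays exponentially. The first two terms of \eqref{expand} therefore contribute $LW_*-J(L)-\frac sdW_*\Delta+O(1)$ to $\frac12\la k\ra$. By Lemma \ref{kernel}, the estimate \eqref{goal} will follow from
\begin{equation}\label{rem}
[R_1]_r+[R_2]_r+[R_3]_r\le CD_r .
\end{equation}

{\it Step 4:} The remainders

For $|h|\le2r$ we have
\begin{equation}\label{bb}
|b|\le\min\big(|h|/2,\,2D_r\big),\qquad\|b(\cdot,h)\|_{L^2}\le|h|\,\|\delta\|_{L^2}\le C|h| .
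\end{equation}
In particular $|(h+ab,z')|\ge|z|/2$ for $0\le a\le1$.

The function $B_1$ is the difference between the tent function $(L-|h|)_+$ and an even mollification of it. It is bounded and supported within distance $2$ of $\{0,\pm L\}$, and $\int(|B_1|+|B_1'|+|B_1''|)\le C$. Thus $[R_1]_1\le C$, and \eqref{leib} with $j=0$ gives $[R_1]_r\le C$ for $r\ge2$.

The product $(1-X)b$ vanishes unless the interval between $t$ and $t+h$ meets $[-1,1]\cup[L-1,L+1]$. For $|h|\le2r$ this confines $t$ to two intervals of length $Cr$, and the same holds for $(1-X)\delta(t+h)$. Hence $|B_2|\le Cr\min(|h|,D_r)$, which gives $[R_2]_1\le C$. Next, with $\chi'$, $\chi''$ and $\delta$ evaluated at $t+h$,
\begin{align*}
B_2'&=\int\big(-\chi(t)\chi'b+(1-X)\delta\big)\,dt,\\
B_2''&=\int\big(-\chi(t)\chi''b-2\chi(t)\chi'\delta+(\partial_tX)\,\delta\big)\,dt,
\end{align*}
where the last term was integrated by parts. Both expressions are bounded by $CD_r$. By \eqref{leib} with $j=1$, we get $[R_2]_r\le CD_r$.

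Finally, \eqref{bb} gives $\int Xb^2dt\le Ch^2$, so $[R_3]_1\le C$. Let $r\ge2$. As $\delta$ and $\delta'$ are bounded, the function $v(z)=\partial_1^2g(h+ab(t,h),z')$ satisfies the hypothesis of \eqref{leib} with $j=2$, uniformly in $t$ and $a$. Here we use that $|\alpha|_*$ counts at most one derivative in $h$. With the same convention as above,
\begin{align*}
\partial_h(Xb^2)&=\chi(t)\chi'b^2+2Xb\delta,\\
\partial_h^2(Xb^2)&=\chi(t)\chi''b^2+4\chi(t)\chi'b\delta+2X\delta^2+2Xb\delta' .
\end{align*}
By \eqref{bb} and the Cauchy--Schwarz inequality, both have norm at most $CrD_r$ in $L^1(dt)$ when $|h|\le2r$. Applying \eqref{leib} and integrating in $t$ and $a$, we find
\[
[R_3]_r\le Cr^{-2}\big(r^{-1}r^3+r^2D_r\big)\le CD_r .
\]
This proves \eqref{rem} and the proposition.
\end{proof}

We first apply the proposition to a single phase, to obtain information on its correlations. We then apply it to two phases.

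\begin{proof}[Proof of Theorem \ref{main}]
{\it Step 1:} Neutral interfaces

Localization depletes the two ends of a slab. The missing charge has to be restored within a bounded distance, since a charged interface would cost $\log L$ when $s=d-1$. Let $\delta_0$ consist of a fixed bump supported in $[-1,5]$, with values in $[-\frac14,0]$ and integral $-1$, together with its mirror image in $[L-5,L+1]$. The corresponding map $\varphi$ sends $[-1,5]$ onto $[0,5]$, and $\int_{-1}^5\chi_L=5$.

For $m=1$ and this strain, $\nu-1$ is therefore a sum of two \emph{end terms} per period. Each has bounded variation and zero integral, and is supported in an interval of length $5$. Their Fourier transforms are $O(\min(|\xi|,|\xi|^{-1}))$, so each has norm $\|\cdot\|_\Lambda\le C$ for all $\Lambda\ge100$. Since $D_r(\delta_0)\le3$ and $\sum_re_r\le C$, Proposition \ref{slab} shows that every phase satisfies
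\begin{equation}\label{Jup}
J(L)\le C+L\big(F_*-\fup(\rho)\big).
\end{equation}
After increasing $C$, this also holds for $0<L<100$.

{\it Step 2:} The thermodynamic limit and the energy at large scales

Integrate \eqref{Jup} against $\lambda e^{-\lambda L}dL$ and use Proposition \ref{cut}. This yields
\begin{equation}\label{apriori}
c\int_0^{\lambda/2}t^{s-1}V(t)\,dt\le C\lambda+F_*-\fup(\rho),\qquad0<\lambda\le1 .
\end{equation}
Letting $\lambda\to0$ and recalling \eqref{Wstar}, we obtain $\fup(\rho)\le F_*\le F_\infty$. There is a phase with $F_\infty=\flo(\rho)$, so the limit \eqref{deff} exists.

Now consider a phase with $F_\infty\le f(\rho)+\eta$. Then $0\le W_\infty-W_*\le\eta$, and hence
\begin{equation}\label{pstar}
|p_\infty-p_*|\le\eta .
\end{equation}
By \eqref{apriori} and \eqref{Vbound}, we have $\int_0^\lambda t^{s-1}V\le C(\lambda+\eta)$ for all $\lambda\le1$. Every strain satisfies $D_r\le C\min(r,L)^{1/2}$, by the Cauchy--Schwarz inequality. We insert the definition \eqref{er}, sum over $r\ge1/t$ using $s\ge1$, and split the resulting integral dyadically. This gives
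\begin{equation}\label{sumD}
\sum_rD_re_r\le C+C\int_0^1\min(t^{-1},L)^{1/2}\,t^{s-1}V(t)\,dt\le C\big(1+\eta L^{1/2}\big).
\end{equation}

{\it Step 3:} The double layer

Fix a smooth odd function $v_0\not\equiv0$, supported in $\{\frac14\le|y|\le\frac12\}$, with $0\le v_0\le\frac1{10}$ on $(0,\infty)$. For $L\ge100$ define
\begin{align*}
v(y)&=L^{-(1+\sigma)/2}\,v_0(y/L)&&\text{if }\sigma<1,\\
v(y)&=(\log L)^{-1/2}\sum_{64\le r\le L}r^{-1}v_0(y/r)&&\text{if }\sigma=1 .
\end{align*}
In both cases $v$ is supported in $\{10\le|y|\le L/2\}$, with $|v|\le\frac1{10}$ and $\|v\|_{H^1}+\|v'\|_\infty\le C$. Moreover,
\begin{equation}\label{layer}
Z:=\int_0^\infty v\ge\frac c{\omega(1/L)},\qquad\|v\|_{2L}\le C .
\end{equation}
The first inequality is immediate. For the second, note that $|\hat v_0(\xi)|\le C\min(|\xi|,|\xi|^{-1})$. This gives $|\hat v(\xi)|\le CL^{(1-\sigma)/2}(L|\xi|)^{-1}$ if $\sigma<1$, and $|\hat v(\xi)|\le C(\log L)^{-1/2}\min(1,|\xi|^{-1})$ if $\sigma=1$. It then suffices to sum over $\xi\in\frac\pi L\Z\setminus\{0\}$.

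We define two strains $\delta_\pm$. They agree with $\delta_0$ outside $[5,L-5]$. On this interval they are determined by the relations
\[
t=\varphi_\pm(t)\mp\int_0^{\varphi_\pm(t)}v,\qquad\text{so that}\qquad\delta_\pm=\frac{\pm v}{1\mp v}\circ\varphi_\pm .
\]
These functions vanish near $t=5$ and $t=L-5$. They satisfy the bounds of Definition \ref{block}, and $\Delta_\pm=-2\pm Z$. Apart from the end terms, the image of $\chi_L\,dt$ under $\varphi_\pm$ has density $1\mp v$ on $[0,L\pm Z]$.

Replace $\delta_-(t)$ by $\delta_-(L-t)$, which reflects the second density, and place the two slabs on $[0,L+Z]$ and $[-L+Z,0]$. Since $v$ is odd, $\nu-1$ is the periodization of $-v$ plus four end terms. Hence
\begin{equation}\label{nu}
\|\nu-1\|_{2L}\le C .
\end{equation}

{\it Step 4:} Comparing two pressures

Let $0<\eta\le\frac1{100}$, and take two phases of density $\rho$ with $F^\pm_\infty\le f(\rho)+\eta$. By \eqref{Jup}, the function
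\[
L\mapsto2C+2\eta L-J^+(L)-J^-(L)
\]
is nonnegative. By Proposition \ref{cut}, its integral against $\eta e^{-\eta L}dL$ is bounded by a constant. So there is $L\in[1/\eta,2/\eta]$ with $-J^+(L)-J^-(L)\le C$.

We apply Proposition \ref{slab} with this $L$ and the strains of Step 3. Using \eqref{sumD} and \eqref{nu}, we obtain
\[
2Lf(\rho)\le2L\big(f(\rho)+\eta\big)-(p_*^+-p_*^-)Z+C .
\]
Therefore $p_*^+-p_*^-\le C/Z\le C\omega(\eta)$, by \eqref{layer}. Exchanging the two phases and using \eqref{pstar}, we conclude that
\begin{equation}\label{two}
|p^+_\infty-p^-_\infty|\le C\omega(\eta).
\end{equation}
Since the pressures are bounded, this remains true for $\frac1{100}\le\eta\le\frac12$.

Letting $\eta\to0$, we see that all phases with $F_\infty=f(\rho)$ have the same pressure, which we denote by $p(\rho)$. The ultrafilter being arbitrary, \eqref{two} proves \eqref{stab} with $p(\rho)$ in place of $\rho f'(\rho)-f(\rho)$.

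{\it Step 5:} Regularity of the free energy

Put $u=\log\rho$, $\phi(u)=f(\rho)/\rho$ and $P(u)=p(\rho)/\rho$. Let $h=|u-u'|$ be small. Take an optimal phase of density $e^{u'}$ and dilate it to the density $e^u$. By \eqref{dil}, the dilated phase has free energy per particle $\phi(u')+P(u')(u-u')+O(h^2)$, and its pressure divided by its density is $P(u')+O(h)$. In particular,
\begin{equation}\label{semi}
\phi(u)\le\phi(u')+P(u')(u-u')+Ch^2,
\end{equation}
and the same holds with $u$ and $u'$ exchanged.

Let $E=|P(u)-P(u')|$. The exchanged inequality shows that the free energy per unit volume of the dilated phase exceeds $f(e^u)$ by at most $C(E+h)h$. By \eqref{two},
\[
E\le Ch+C\omega\big(C(E+h)h\big).
\]
If $\kappa=0$, this gives $E\le C|\log h|^{-1/2}$, as $E$ is bounded. If $\kappa>0$, then either $E\le Ch$ or $E\le C(Eh)^{\kappa/2}$, and in both cases $E\le Ch^{\kappa/(2-\kappa)}$. Thus $P$ is continuous, and \eqref{semi} together with its exchanged version gives $\phi'=P$. It follows that $f'=\phi+P$ has the stated modulus of continuity, and that $p(\rho)=\rho f'(\rho)-f(\rho)$.
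\end{proof}

For $s>d$ no strain is needed. As in \cite{bck}, the gain comes from the contrast between the two densities.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\rho=\frac12(\rho_++\rho_-)$, and take phases of densities $\rho_\pm$ with $F^\pm_\infty=\flo(\rho_\pm)$. For $L\ge100$, we apply Lemma \ref{tiling} to two blocks with $\delta=0$, centered in adjacent boxes with sides $L+3,M+3,\dots,M+3$. As $M\to\infty$, the mean density tends to $\rho L/(L+3)$. Since $\fup$ is locally Lipschitz, the left side in Lemma \ref{tiling} is at least $2L\fup(\rho)-C$ per unit area.

The function $\int\chi_L(t)\chi_L(t+z_1)\,dt$ is at most $L$, and also at most $L-\min(|z_1|,L)+C$. We use the first bound against $g^\sharp$ and the second against $g^\flat$, which is now integrable. For the two blocks this gives
\begin{equation}\label{self}
\mathcal A(I)\le LW^\pm_\infty-J^\pm(L)-\frac{\rho_\pm^2}2\int g^\flat(z)\min(|z_1|,L+3)\,dz+C .
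\end{equation}

Let $\nu$ be the function on $\R$ equal to $\rho_+$ and $\rho_-$ on the alternating layers of width $L+3$, so that $n(x)\le\nu(x_1)$. Let $\Omega$ be the set of $(y,z)$, with $y$ in one period of $\nu$ and $z\in\R^d$, such that $y$ and $y+z_1$ lie in different layers. Pairs of blocks in the same layer contribute $o(M^{d-1})$ to $\mathcal M$, and the kernel $g^\sharp$ contributes $O(M^{d-1})$ between different layers. Hence
\begin{equation}\label{cross}
\limsup_{M\to\infty}M^{1-d}\mathcal M\le\frac12\iint_\Omega g^\flat(z)\,\nu(y)\,\nu(y+z_1)\,dy\,dz+C .
\end{equation}
The two integral terms in \eqref{self} add up to $-\frac12\iint_\Omega g^\flat(z)\nu(y)^2$. After symmetrization, their sum with the integral term in \eqref{cross} is
\[
-\frac14\iint_\Omega g^\flat(z)\big(\nu(y)-\nu(y+z_1)\big)^2\le-\frac12(\rho_+-\rho_-)^2\int_{|z|\le L}g^\flat(z)|z_1|\,dz .
\]
Let $H(L)=\int_1^{\max(L,1)}a^{d-s}\,da$. With Lemma \ref{local}, we arrive at
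\[
2L\fup(\rho)\le L\big(\flo(\rho_+)+\flo(\rho_-)\big)-J^+(L)-J^-(L)-c(\rho_+-\rho_-)^2H(L)+C .
\]
After increasing $C$, this holds for all $L>0$. Integrating against $\lambda e^{-\lambda L}dL$ and using Proposition \ref{cut}, we get
\[
\fup(\rho)\le\frac{\flo(\rho_+)+\flo(\rho_-)}2+\lambda\big(C-c(\rho_+-\rho_-)^2H(1/\lambda)\big),\qquad0<\lambda\le1 .
\]
Taking $\rho_+=\rho_-$ and $\lambda\to0$ shows that the limit \eqref{deff} exists. Taking $\lambda=\eta$ gives the stated implication, because $H(1/\eta)\ge c\,\omega(\eta)^{-2}$. Since $\omega(\eta)\to0$ as $\eta\to0$, the continuous function $f$ is strictly midpoint convex, hence strictly convex.
\end{proof}

It remains to specialize Theorem \ref{main} to the electron gas.

\begin{proof}[Proof of Corollary \ref{cor}]
For the classical gas at $\rho=1$ and $T=1/\beta$, we have $p(\Gamma)=T+W(\Gamma)/2N$. The Gibbs measure minimizes $F$, so by \eqref{stab} its mean energy per particle converges to a number $w(\beta)$. By scaling, the pressure at temperature $1$ and density $\rho$ equals $\rho+\frac12\rho^{3/2}w(\sqrt\rho)$. Hence $w$ is continuous.

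Let $\mathcal E$ be one of the two events $\{\pm(W/N-w(\beta))\ge t\}$. The Gibbs measure conditioned on $\mathcal E$ has free energy $F(N,\sqrt N)-T\log\mathbf P_{N,\beta}(\mathcal E)$. Suppose that $\mathbf P_{N,\beta}(\mathcal E)\ge e^{-\beta\eta N}$ for infinitely many $N$. Apply \eqref{stab} to the conditioned measures for these $N$, and to the Gibbs measures for the others. We find $t\le C|\log\eta|^{-1/2}$, which is false for $\eta=e^{-C'/t^2}$ with $C'$ large. This proves the first item.

For the quantum gas at $T=0$, the ground states satisfy
\[
\ell^{-2}(K+W)\to f(\rho),\qquad\ell^{-2}\big(K+\tfrac12W\big)\to\rho f'(\rho)-f(\rho).
\]
These two relations determine the limits of $\ell^{-2}K$ and $\ell^{-2}W$ as continuous functions of $\rho$, which is the second item.

For the third item, \eqref{stab} gives $t\le C|\log\eta|^{-1/2}$ for every $\eta\in(0,\frac12]$ such that $f_0\le f(\rho)+\eta$. The choice $\eta=e^{-C'/t^2}$ with $C'$ large is therefore excluded, so that $f_0>f(\rho)+e^{-C'/t^2}$.
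\end{proof}

\end{document}
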